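\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bS}{\mathbf S}
\newcommand{\bsig}{\boldsymbol\sigma}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\sM}{\mathsf M}
\newcommand{\sD}{\mathsf D}
\newcommand{\ot}{\otimes}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
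\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Sublinear Growth of Operator Entanglement\\ in the Heisenberg Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A local observable of a quantum spin chain becomes entangled in operator
space as it evolves. The growth is expected to be linear in time for
chaotic chains and much slower for chains solvable by the Bethe ansatz.
For the isotropic spin $1/2$ Heisenberg chain on the infinite line, we
prove that the von Neumann operator entanglement of any local operator
across any bond is $O(t^{1-\delta})$, where $\delta>0$ is an absolute
constant. The proof expresses the annihilator of a Bethe string through a
unitary carrier, and shows that the evolved operator pairs almost all
string modes of a half chain with their copies. It follows that evolved
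local operators are approximated by matrix product operators of
subexponential bond dimension.
\end{abstract}

\section{Introduction}\label{sec:intro}

The spin $1/2$ Heisenberg chain is the oldest model solved by the Bethe
ansatz. Its Hamiltonian is
\[
H=\sum_{x\in\Z}(P_{x,x+1}-1),
\]
where $P_{x,x+1}$ exchanges two neighboring spins. Let $O$ act on finitely
many sites, with $\tau(O^\dagger O)=1$ for the normalized trace $\tau$, and
put $O(t)=e^{itH}Oe^{-itH}$. Across the bond $(x_0,x_0+1)$ there is a
Schmidt decomposition $O(t)=\sum_j\sqrt{p_j}\,X_j\ot X'_j$ with
$\tau$-orthonormal factors and $p_1\ge p_2\ge\cdots$. The
\emph{operator entanglement} \cite{Za,PP} is
\[
\cS_{x_0}(O(t))=-\sum_j p_j\log p_j .
\]

The Lieb--Robinson bound \cite{LR} shows that it grows at most linearly
for any short range Hamiltonian, and chaotic chains are believed to attain
this rate \cite{JHN,BKP}. Prosen and \v Znidari\v c \cite{PZ} proposed that
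integrable chains behave differently, and the growth in the Heisenberg
chain is conjectured to be logarithmic \cite{ADM,Al}. Logarithmic bounds
are known for free fermions \cite{PP,Du}, for the rule 54 automaton
\cite{KMPV,ADM}, for hard core gases \cite{Me}, and for several classes of
circuits whose gate obeys the braid relation \cite{Po1}. For the
Heisenberg chain the evidence is numerical and heuristic, and to our
knowledge even linear growth has not been excluded. Integrability alone
does not decide the matter. Pozsgay \cite{Po2} has found an integrable
circuit with growth $\sqrt t$, and Jacoby and Gopalakrishnan \cite{JG}
argue that a finite Heisenberg chain eventually reaches a volume law.

The mechanism behind slow growth is easiest to see for free fermions. Take
a wave packet on the left of the bond and follow it through the time $t$.
Most packets arrive far from the support of $O$, so their annihilators
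commute with $O(t)$. When $O(t)$ is viewed as a vector in two copies of the
chain, such a mode forms a pure pair with its copy and carries no entropy.

In the Heisenberg chain the particles are the bound states of $n$ magnons,
called strings, with $n$ arbitrary. Removing one string displaces all the
others, so its annihilator is not localized. Moreover the trace describes
a dense gas, in which the position of a mode depends on all the other
strings.

Our main result is Theorem \ref{th:main}, which gives
\[
\cS_{x_0}(O(t))\le C_O\,t^{1-\delta}\qquad (t\ge1,\ x_0\in\Z)
\]
with an absolute constant $\delta>0$. Thus operator entanglement in the
Heisenberg chain is sublinear. We do not prove the logarithmic law, and the
$\delta$ obtained here is small. An application to matrix product
operators is Corollary \ref{cor:mpo}.

The proof rests on the formula (Proposition \ref{pr:Z})
\[
Z_n(\lambda)=\sum_x v_{x+1}(\lambda)\,G_x(\lambda)
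\]
for the annihilator of an $n$-string with rapidity $\lambda$. Here $G_x$
describes a unitary carrier of dimension $d=n(n+2)$ which travels from the
left up to the site $x$, and $v_{x+1}$ absorbs it. The formula lets us
locate the Fourier modes of $Z_n$ on the chain. A fraction $1/(d+1)$ of the
available modes is occupied, and the annihilators of nearby rapidities map
approximately into a common subspace of relative dimension $1/d$. Together
these two numbers force the pairing of the modes with their copies to be
almost the largest that Fermi statistics allows. Such a state has little
entropy.

We use the Plancherel theorem of Babbitt and Thomas \cite{BT}, so no string
hypothesis is involved. String operators on the infinite line go back to
Kulish and Sklyanin \cite{KS}. The reducible tensor product behind
Proposition \ref{pr:Z} is that of the fusion relations \cite{KR,CP}, which
also underlie the quasilocal charges \cite{IMP} and their relation to
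string densities \cite{IQDB}. The densities that we find are those of
Takahashi \cite{Ta} at infinite temperature. Our Fourier variable is the
linearizing coordinate of generalized hydrodynamics \cite{DSY}, and we
measure pairing by the pseudospin of Yang \cite{Ya}. The word carrier is
borrowed from box-ball systems \cite{TM}.

\section{Strings and Carriers}\label{sec:strings}

We denote the two states of a site by $0$ (empty) and $1$ (a magnon). Let
$\cH$ be the Hilbert space spanned by the configurations with finitely many
magnons. For an interval $I\subset\Z$ let $\cH_I$ be the subspace with all
magnons in $I$, and $\Pi_I$ the projection on it. The letters $C$ and $c$
stand for positive absolute constants, which may change from line to line.
Set
\begin{gather*}
e_k(u)=\frac{u+ik/2}{u-ik/2},\qquad
\phi_k(u)=i\partial_u\log e_k(u)=\frac{k}{u^2+k^2/4},\\
\xi(z)=e_1(-z),\qquad \zeta(z,z')=\frac{z-z'-i}{z-z'} .
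\end{gather*}
When an argument of $\zeta$ is a set, the product over its elements is
meant. For a finitely supported $\psi$ with $M$ magnons put
\[
\hat\psi(z_1,\dots,z_M)=\sum_{x_1<\dots<x_M}\psi(x_1,\dots,x_M)
\sum_{\pi\in\mathfrak S_M}\prod_{j<l}\zeta(z_{\pi j},z_{\pi l})
\prod_j\frac{\xi(z_{\pi j})^{x_j}}{iz_{\pi j}+1/2}.
\]
A \emph{string} $\fs=(n,\lambda)$, with $n\ge1$ and $\lambda$ real, is the
set of the $n$ roots $\lambda+i(2j-n-1)/2$, $1\le j\le n$. One has
\[
|\zeta(\fs,\fs')|^{-2}=
\frac{(\lambda-\lambda')^2+(n-n')^2/4}{(\lambda-\lambda')^2+(n+n')^2/4}.
\]
Let $\omega(\fs,\fs')$ be the square root of this quantity having the sign
of $n-n'$, or the sign of $\lambda-\lambda'$ if $n=n'$. Let $\cF$ be the
fermionic Fock space over $\bigoplus_{n\ge1}L^2(\mathbb R)$. Its vectors are
antisymmetric functions $F(\fs_1,\dots,\fs_r)$, $r\ge0$, with squared norm
$\sum_r\frac1{r!}\sum_{n_1,\dots,n_r}\int|F|^2d\lambda_1\cdots d\lambda_r$.

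\begin{theorem}[Babbitt--Thomas \cite{BT}]\label{th:BT}
The map which sends $\psi$ to the function
\begin{equation}\label{eq:BT}
\prod_j(2\pi n_j)^{-1/2}\prod_{j<l}\omega(\fs_j,\fs_l)\;
\hat\psi(\fs_1\cup\dots\cup\fs_r)
\end{equation}
extends to a unitary map $\cH\to\cF$. It turns $H$ into multiplication by
$-\sum_j\phi_{n_j}(\lambda_j)$.
\end{theorem}

We have written the theorem in rapidity variables. The normalization is
explained in Appendix \ref{app:norm}. From now on we identify $\cH$ with
$\cF$.

\begin{example}
For two adjacent magnons and $\fs=(2,\lambda)$ one finds
$|\hat\psi(\fs)|=2/(\lambda^2+1)$. They are therefore bound with
probability $\frac1{4\pi}\int 4(\lambda^2+1)^{-2}d\lambda=\frac12$.
\end{example}

Let $\scc_n(\lambda)F=F((n,\lambda),\,\cdot\,)$ be the Fock annihilator. We
introduce the multiplication operators
\begin{gather*}
T_k(u)=\prod_z e_k(u-z),\qquad Q_k(u)=i\partial_u\log T_k(u),\\
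D_n=T_{n-1}T_{n+1},\qquad Y_n=Q_{n-1}+Q_{n+1},
\end{gather*}
where $z$ runs over the roots of all strings present. A string
$(n',\lambda')$ contributes to $T_k(u)$ the factors $e_j(u-\lambda')$ with
$j=|k-n'|+1,|k-n'|+3,\dots,k+n'-1$. Hence $T_k(u)$ is unitary for real $u$,
and on states with $M$ magnons
\begin{equation}\label{eq:Qbound}
|Q_k(u)|+|Q_k'(u)|\le CM\qquad(|\Im u|\le 1/4).
\end{equation}
For $\fs=(n,\lambda)$ the products telescope to
\begin{equation}\label{eq:zeta}
\frac1{\zeta(\fs,z)}=e_n(\lambda-z-\tfrac i2),\qquad
\frac{\zeta(z,\fs)}{\zeta(\fs,z)}=e_{n-1}(\lambda-z)\,e_{n+1}(\lambda-z).
\end{equation}
Since $\overline{\zeta(\fs,\fs')}=\zeta(\fs',\fs)$, the function
$\prod_j\omega(\fs,\fs_j)\zeta(\fs,\fs_j)$ is a square root of
$D_n(\lambda)^{-1}$, smooth in $\lambda$. We denote it by
$D_n(\lambda)^{-1/2}$ and set
\[
Z_n(\lambda)=D_n(\lambda)^{1/2}\scc_n(\lambda),\qquad
Z_n^\vee(\lambda)=D_n(\lambda)^{-1}Z_n(\lambda).
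\]
Thus $Z_n$ replaces $\hat\psi$ by
$(2\pi n)^{-1/2}\hat\psi(\fs\cup\cdot)/\zeta(\fs,\cdot)$, and $Z_n^\vee$
does the same with $\zeta(\cdot,\fs)$ in the denominator. The reflection
$\mathcal R:x\mapsto1-x$ replaces $\hat\psi(z)$ by $(-1)^M\hat\psi(-z)$.
Consequently
\begin{equation}\label{eq:refl}
Z_n^\vee(\lambda)=(-1)^n\,\mathcal R\,Z_n(-\lambda)\,\mathcal R .
\end{equation}

We next describe these operators on the chain. Let $V_k$ be the space of
$k$ bosons in two modes $\sa_0,\sa_1$. It carries the spin $k/2$
representation $\bS$. Its basis vectors $\ket l$ are labeled by the
\emph{load} $l=\sa_1^\dagger\sa_1$. On $V_k\ot\C^2$ put
\begin{gather*}
\mathsf P=\sum_{\alpha,\beta}\sa_\alpha^\dagger\sa_\beta\ot\ket\beta\bra\alpha
=\frac k2+\bS\cdot\bsig,\\
L^{(k)}(u)=\frac{w+\mathsf P}{w+k},\qquad w=iu+\frac{1-k}2 .
\end{gather*}
The eigenvalues of $L^{(k)}(u)$ are $1$ and $e_{k+1}(u)$, with
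multiplicities $k+2$ and $k$. It is unitary for real $u$, and it fixes the
empty carrier on an empty site. On finitely supported states we may
therefore define
\[
\sM^{(k)}_x(u)=L^{(k)}_x(u)L^{(k)}_{x-1}(u)\cdots\ket0 ,
\]
where the subscripts are sites and the carrier starts empty on the far left.

We need three standard facts of the algebraic Bethe ansatz \cite{KRS,KBI}.
First, for generic parameters the two orders in which two carriers can pass
are intertwined by an invertible $R$ matrix, which preserves the total load
and fixes the empty state. Second, the operators
$\mathsf C(z)=\xi(z)^b\bra1\sM^{(1)}_b(z+i/2)$, with $b$ to the right of
the support, satisfy
$\hat\psi=\bra{\mathrm{vac}}\mathsf C(z_1)\cdots\mathsf C(z_M)\psi\rangle$.
Third, fusion gives
\begin{equation}\label{eq:fusion}
\prod_{z\in(n,\lambda)}\mathsf C(z)
=e_n(\lambda)^{-b}\bra n\sM^{(n)}_b(\lambda+i/2).
\end{equation}

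The carrier of main interest is the pair
\[
\cV_n=V_{n-1}\ot V_{n+1},\qquad
K(\lambda)=L^{(n-1)}(\lambda)L^{(n+1)}(\lambda),\qquad
d=\dim\cV_n=n(n+2).
\]

\begin{lemma}\label{lem:unload}
Let the carrier $L^{(n)}(u)$ or $K(u)$ travel over empty sites. There is
$r_0\le Cn(n^2+|u|^2)$ such that the following holds for
$|\Im u|\le c/r_0$. After $r$ sites, the component in which the carrier is
not empty has norm at most $C2^{-r/r_0}$. The limiting map $U(u)$, from
the initial state of the carrier to the state left on the sites, is
analytic and has singular values in $[\frac12,2]$.
\end{lemma}

\begin{proof}
For real $u$, a carrier in $V_k$ with load $l$ deposits a magnon with
probability $l(k-l+1)/|w+k|^2\ge l/|w+k|^2$. Its mean load thus decays at
least at the rate $|w+k|^{-2}$. For $K$ we apply this to the two carriers
in turn. So over $r_0$ sites the map from nonempty to nonempty states has
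norm at most $\frac14$. As $\|\partial_uL^{(k)}\|\le C$, the norm stays below
$\frac12$ for $|\Im u|\le c/r_0$. An empty carrier remains empty, and we
iterate. The last assertion follows, after decreasing $c$, from Cauchy's
estimate, because $U(u)$ is an isometry for real $u$.
\end{proof}

\begin{lemma}\label{lem:eigen}
Let $\psi$ be finitely supported. If $\psi_b=\bra0\sM^{(k)}_b(u)\psi$
converges exponentially fast as $b\to\infty$, its limit is $T_k(u)\psi$.
\end{lemma}

\begin{proof}
Let $\psi$ have $M$ magnons. Then $\hat\psi_b(z)$ is the amplitude for
$M+1$ carriers to empty the chain and end in the state $f$, in which the
first is empty and the others are full. Beyond a site $b_0$ it has the form
$\bra f\mathcal T^{\,b-b_0}\ket\chi$. Here $\mathcal T$ is
$\prod_j\xi(z_j)$ times the passage over a site which is empty both before
and after. Load can only move to a later carrier, so $\mathcal T$ is
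triangular and $\mathcal Tf=f$. If exactly the carriers $z_j$ with $j\in A$
are empty, the diagonal entry is $\prod_{j\in A}\xi(z_j)$ times a factor
independent of $z$. Hence $1$ is a simple eigenvalue for almost every
configuration of strings.

By exponential convergence, $\hat\psi_b$ converges at almost every
configuration. Its limit must be the contribution of the eigenvalue $1$.
This is a rational function, which we may compute for generic parameters.
Let $\mathsf R$ be the product of $R$ matrices which moves the first carrier
to the last place. In the new order $\bra f$ is a left eigenvector, so
$\bra f\mathsf R\mathcal T=\bra f\mathsf R$. The contribution is therefore
\[
\frac{\bra f\mathsf R\ket\chi}{\bra f\mathsf R\ket f}
=\frac{\hat\psi(z)}{\bra f\mathsf R\ket f}.
\]
The denominator is a product of one factor for each $z_j$. For $M=1$ a
geometric series gives its inverse as
$\frac{w-(w-1)\xi}{w+k-(w+k-1)\xi}=e_k(u-z)$.
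\end{proof}

For $\psi$ finitely supported in $(-\infty,x]$ it follows that
\begin{equation}\label{eq:TU}
T_k(u)\psi=U(u)\sM^{(k)}_x(u)\psi,\qquad
D_n(u)\psi=U(u)K_x(u)K_{x-1}(u)\cdots\ket{00}\psi .
\end{equation}
For real $u$ the first formula is Lemma \ref{lem:eigen}, and the second is
the product of two instances of it. Both extend analytically to the range
of Lemma \ref{lem:unload}.

Now consider $V_n\ot V_n$, with bosons $\sa,\sbb$ and spins $\bS_1,\bS_2$.
The map $E=\sum_\alpha\sbb_\alpha^\dagger\sa_\alpha$ sends it onto $\cV_n$
and preserves the total load. On the component of total spin $j$ one has
$E^\dagger E=j(j+1)$. So the kernel of $E$ is spanned by the unit singlet
$\ket o$, whose sign we fix by $\langle0,n|o\rangle=(n+1)^{-1/2}$. Let
$E^{-1}:\cV_n\to o^\perp$ be the inverse of $E$, and put
\begin{align*}
G_x(\lambda)&=e_n(\lambda)^{-x}K_x(\lambda)K_{x-1}(\lambda)\cdots\ket{00},\\
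v(\lambda)&=\sqrt{\frac2\pi}\;
\frac{\bra o\,\bS_2\cdot\bsig\,E^{-1}}{(i\lambda-n/2)(i\lambda+n/2+1)}
\;:\;\cV_n\ot\C^2\to\C^2 .
\end{align*}

\begin{proposition}\label{pr:Z}
On finitely supported states
$Z_n(\lambda)=\sum_{x\in\Z}v_{x+1}(\lambda)G_x(\lambda)$ for almost every
$\lambda$.
\end{proposition}

\begin{proof}
Let $\mathbf L=L^{(n)}(\lambda-i/2)L^{(n)}(\lambda+i/2)$ act on
$V_n\ot V_n\ot\C^2$. Its parameters are $w_1=i\lambda-n/2+1$ and
$w_2=w_1-1$. The operator $K(\lambda)$ has the same two parameters and the
same denominator. Their common numerator is
\[
w_1w_2+\sum_{\alpha,\beta}\bigl(w_1\sbb_\alpha^\dagger\sbb_\beta
+w_2\sa_\alpha^\dagger\sa_\beta
+\sbb_\alpha^\dagger E^\dagger\sa_\beta\bigr)\ot\ket\beta\bra\alpha .
\]
The commutator of $E$ with the bracket is
$\sbb_\alpha^\dagger(w_2-w_1+N_\sbb-N_\sa)\sa_\beta$, where $N_\sa$ and
$N_\sbb$ count the bosons. It vanishes on $V_n\ot V_n$, so
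\begin{equation}\label{eq:EK}
E\,\mathbf L=K E .
\end{equation}
In particular $\mathbf L$ preserves $\ket o\ot\C^2$. By Schur's lemma it
acts there as a scalar. Pairing with $\bra{0,n}$ on an empty site shows that
the scalar is $w_2/(w_2+n)=e_n(\lambda)$.

The numerator also equals
$(i\lambda+1+\bS_1\cdot\bsig)(i\lambda+\bS_2\cdot\bsig)$. We have
$\bra o\bS_1=-\bra o\bS_2$ and $\bra o\,i\bS_1\times\bS_2=\bra o\bS_2$, and
hence
\[
e_n(\lambda)^{-1}\bra o\mathbf LE^{-1}=\sqrt{2\pi}\,v(\lambda).
\]
Apply $\mathbf L_b\mathbf L_{b-1}\cdots$ to $\ket{00}$ and sum over the site
at which the carrier falls into the singlet. Since
$E\ket{00}=\sqrt{n(n+1)}\,\ket{00}$, we get
\[
\frac{e_n(\lambda)^{-b}}{\sqrt{2\pi n}}\bra{0,n}\mathbf L_b\mathbf L_{b-1}\cdots\ket{00}
=\sum_{x<b}v_{x+1}G_x+\sqrt{\frac{n+1}{2\pi}}\bra{0,n}E^{-1}G_b .
\]
The operator $v$ kills the empty carrier on an empty site. So by Lemma
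\ref{lem:unload} the sum converges and the last term tends to zero, both
exponentially. By (\ref{eq:fusion}), Lemma \ref{lem:eigen} and
(\ref{eq:zeta}), the left side tends to $Z_n(\lambda)$.
\end{proof}

We use this series as the definition of $Z_n(\lambda)$ for all $\lambda$ on
or near the real axis. The partial trace of $v$ over the site is zero, and
$\|v\|\le Cn/(n^2+|\lambda|^2)$ for $|\Im\lambda|\le\frac14$. The covectors
$\bra o\bS_2$ have spin $1$, where $E^\dagger E=2$. Thus for real $\lambda$
the normalized trace of $v^\dagger v$ is
\begin{equation}\label{eq:rho}
\rho_n(\lambda)=\frac1{4\pi(\lambda^2+n^2/4)(\lambda^2+(n+2)^2/4)},\qquad
n\int\rho_n=\frac1{(n+1)(n+2)} .
\end{equation}

\begin{lemma}\label{lem:strip}
For $0\le\Im\lambda\le\frac12$ and all $r$ one has
$\|e_n(\lambda)^{-r}K_r(\lambda)\cdots K_1(\lambda)\|\le(n+1)^2$.
\end{lemma}

\begin{proof}
The function is analytic and bounded in the strip, and unitary on the real
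axis. By the maximum principle it suffices to treat $\Im\lambda=\frac12$.
There $L^{(n)}(\lambda-i/2)$ is unitary. Transposition on $V_n$, followed by
a unitary conjugation, sends $\bS$ to $-\bS$. It turns
$e_n(\lambda)^{-1}L^{(n)}(\lambda+i/2)=(w_2+\mathsf P)/w_2$ into
$(w_2+n-\mathsf P)/w_2=L^{(n)}(\lambda-i/2)^{-1}$. So the product of these
factors over $r$ sites is the partial transpose of a unitary, and its norm
is at most $n+1$. We conclude by (\ref{eq:EK}) and
$\|E\|\,\|E^{-1}\|\le n+1$.
\end{proof}

Passage over a maximally mixed site acts on the state of the carrier by
$\mathcal E(X)=\frac12\Tr_{\C^2}K(X\ot1)K^\dagger$. The following estimate
is proved in Appendix \ref{app:mix}.

\begin{lemma}\label{lem:mix}
Let $R\ge2$, $n\le R$, and let $\lambda$ be real with $|\lambda|\le R+1$.
For any density matrix $X$ on $\cV_n$ and any $0\le r_1\le r_2$,
\[
\Bigl\|\sum_{r=r_1}^{r_2}\bigl(\mathcal E^r(X)-d^{-1}\bigr)\Bigr\|\le R^C .
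\]
\end{lemma}

\section{Operator Entanglement}\label{sec:main}

This section is devoted to the following result.

\begin{theorem}\label{th:main}
There is an absolute constant $\delta>0$ with the following property. For
every local operator $O$ there is $C_O$ such that
$\cS_{x_0}(O(t))\le C_O\,t^{1-\delta}$ for all $t\ge1$ and $x_0\in\Z$.
\end{theorem}

We may assume that $t$ is large, depending on $O$. Let $\|\cdot\|_2$ be the
Hilbert--Schmidt norm. Put $N=\lceil C_0t\rceil$, let $H'$ be the part of $H$
inside $(-4N,4N]$, and set
\[
\Phi_I=2^{-|I|/2}\Pi_I,\qquad \Phi_{I,s}=e^{-isH'}\Phi_I .
\]
By the Lieb--Robinson bound \cite{LR,BHV} we can fix $C_0$ so that the
following holds for $|s|\le t$. The evolution of a fixed local operator
under $H$ or $H'$ differs by at most $e^{-cN}$ from its evolution under the
bonds within distance $N/8$ of its support. For
$(-N,N]\subset I\subset(-2N,2N]$ this has three consequences, each valid up
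to $e^{-cN}$.
\begin{itemize}
\item[(L1)] $O(t)$ equals an operator $W$ supported in $(-N/4,N/4]$, which
is unitary if $O$ is.
\item[(L2)] In $\Phi_{I,s}$ the two end sites of $(-4N,4N]$ are empty.
Hence $\Phi_{I,s}=e^{-isH}\Phi_I$ by Duhamel's formula.
\item[(L3)] If $|x|\le N/4$, the state $\Phi_{I,s}\Phi_{I,s}^\dagger$
commutes, in trace norm, with all unitaries on the sites $x,x+1$. So these
sites are maximally mixed and independent of the others.
\end{itemize}

It is enough to prove, for unitary $O$ and an absolute $\delta_0>0$, that
\begin{equation}\label{eq:goal}
\cS_{x_0}(W)\le CN^{1-\delta_0}\qquad(|x_0|\le N/4).
\end{equation}
Across the other bonds $W$ is a product. To deduce the theorem, note that
any decreasing Schmidt weights obey $p_j\le1/j$, so that
\begin{equation}\label{eq:markov}
\sum_{j>D}p_j\le\cS/\log D .
\end{equation}
Expand a general $O$ in products of Pauli matrices and truncate each term
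by (\ref{eq:markov}). For $O(t)$ this gives
$\sum_{j>D}p_j\le C_ON^{-\delta_0/2}$ with
$\log D\le C_ON^{1-\delta_0/2}$. The Lieb--Robinson bound also gives
$\sum_{j>16^r}p_j\le C_Oe^{-cr}$ for $r\ge N$. By Gibbs' inequality
$\cS\le C+2\sum_jp_j\log j$, and the theorem follows with
$\delta=\delta_0/2$.

In the rest of the section $O$ is unitary. We fix $x_0$ and put
\[
I_0=(-N,x_0],\qquad h=N^{-3/4},\qquad\Delta=N^{7/8}.
\]
Let $R$ be an integer with $2\le R\le N^{1/10}$. A \emph{cell} is a pair
$(n,\Lambda)$ with $\Lambda=[\mu,\mu+h)$ and $\mu\in h\Z$. It is
\emph{good} if $n\le R$ and $\Lambda\subset[-R,R]$. Within a cell we drop
the index $n$ from $Z_n,D_n,Y_n$, and we write
\[
F[y]=h^{-1/2}\int_\Lambda e^{-iy(\lambda-\mu)}F(\lambda)\,d\lambda .
\]
Let $\eta_k(u)=\frac{k/2}{u^2+(k+1)^2/4}$ and
$\eta=\eta_{n-1}+\eta_{n+1}$. A direct calculation gives
\begin{equation}\label{eq:ratio}
\phi_n-\eta=2\pi(d+1)\rho_n .
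\end{equation}

\begin{definition}\label{def:modes}
The \emph{modes} of a cell are the operators
\[
\scc_y=\scc_n\bigl[y+\tfrac12|I_0|\eta(\mu)\bigr],\qquad y\in(2\pi/h)\Z .
\]
Set
\[
y_x=x\phi_n(\mu)-(x+N)\eta(\mu),\qquad
y_*=y_0+t\bigl(\eta'(\mu)-\phi_n'(\mu)\bigr).
\]
In a good cell consider the modes with
$y_{-N}+\Delta\le y\le y_{x_0}-\Delta$. Those with $y\le y_*-\Delta$ form
the \emph{family} $\cY^-$, and those with $y\ge y_*+\Delta$ form the family
$\cY^+$.
\end{definition}

It will turn out that $y_x$ labels the mode located at the site $x$, and
that the mode $y_*$ reaches $O$ in time $t$.

The modes of all cells annihilate an orthonormal basis of the one-particle
space. Hence $\cF$ is the tensor product of the Fock spaces of the
families and the Fock space of the remaining modes. Take $I=(-N,b]$ with
$N\le b\le2N$. We write $\cH_I=\cH_{I_0}\ot\cH_{(x_0,b]}$ and embed the
first factor alone in $\cF$. Then
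\[
\Psi=W\Phi_I
\]
is a unit vector among the Hilbert--Schmidt operators on
$\cF\ot\cH_{(x_0,b]}$. Its reduced state on $\cF\ot\cF^*$ does not depend on
$b$ and has entropy $\cS_{x_0}(W)$. As $W$ is unitary, its marginal on
either copy of $\cF$ is $\Phi_{I_0}^2$. Let $\cS(\cY^\pm)$ and
$\cS(\mathrm{rest})$ be the entropies of a family and of the remaining
modes, both copies being taken together. We shall show
\begin{align}
\cS(\cY^\pm)&\le R^CN^{3/16}\log N,\label{eq:A}\\
\cS(\mathrm{rest})&\le C\bigl(N/R+R^CN^{7/8}\bigr)\log N.\label{eq:B}
\end{align}
There are at most $2R^2N^{3/4}$ good cells. By subadditivity,
\[
\cS_{x_0}(W)\le C\bigl(N/R+R^CN^{15/16}\bigr)\log N,
\]
and taking $R$ to be a small power of $N$ yields (\ref{eq:goal}).

Both estimates depend on knowing where the modes are. Let
\[
Z^{>x}=\sum_{x'\ge x}v_{x'+1}G_{x'},\qquad
Z^{\vee,\le x}(\lambda)=(-1)^n\,\mathcal R\,Z^{>-x}(-\lambda)\,\mathcal R .
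\]
These are the part of $Z$ with vertex to the right of $x$, and by
(\ref{eq:refl}) the part of $Z^\vee$ with vertex at or to the left of $x$.

\begin{lemma}\label{lem:density}
Let $I=(a,b]\subset(-2N,2N]$, $n\le R$, and let $\lambda$ be real with
$|\lambda|\le R+1$. Then
\[
\|Z(\lambda)\Phi_I\|_2^2=|I|\rho_n(\lambda)+O(R^C\sqrt N),
\]
and $\|Z^{>x}(\lambda)\Phi_I\|_2\le R^C\sqrt N$ for $a\le x\le b$.
\end{lemma}

\begin{proof}
The terms $v_{x'+1}G_{x'}\Phi_I$ vanish for $x'<a$. Those with $x'\ge b$
have total norm at most $R^C$ by Lemma \ref{lem:unload}. The others are
mutually orthogonal, since each is traceless on its last site. Their squared
norms are the expectations of $\frac12\Tr_{\C^2}v^\dagger v$ in the states
$\mathcal E^{x'-a}(\ket{00}\bra{00})$. Apply Lemma \ref{lem:mix} and
(\ref{eq:rho}).
\end{proof}

\begin{lemma}\label{lem:conc}
Let $I=(a,b]\subset(-2N,2N]$, $n\le R$ and $\mu\in[-R,R]$. Assume either
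that $s=0$ and $a\le x\le b$, or that $I\supset(-N,N]$, $0\le s\le t$ and
$|x|\le N/4$. Put $\bar Y=(x-a)\eta(\mu)-s\eta'(\mu)$. Let $\E$ refer to the
state $\Phi_{I,s}\Phi_{I,s}^\dagger$ reduced to the sites $\le x$, the other
sites being emptied. Then
\begin{equation}\label{eq:conc}
\E\exp\bigl(2|Y(\mu)-\bar Y|/\sqrt N\bigr)\le C .
\end{equation}
Moreover let $X$ be a contraction acting on the sites $(x,4N]$. If
$|\lambda-\mu|\le N^{-1/2}$ and $\Im\lambda\ge0$, then
\begin{equation}\label{eq:decay}
\|Z^{>x}(\lambda)X\Phi_{I,s}\|_2\le
N^C\exp\bigl(-(x\phi_n(\mu)-\bar Y)\Im\lambda\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Take a single carrier $L=L^{(k)}(u)$ with $k=n\pm1$, $u=\mu+i\kappa$ and
$\kappa=\pm2/\sqrt N$. Let $f(s)=\|\sM_x(u)\Phi_{I,s}\|_2^2$. Note that
$\|\sM_x(u)\|\le e^{C\sqrt N}$ on states supported in $(-4N,4N]$, so errors
of size $e^{-cN}$ are harmless. By Schur's lemma
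$\frac12\Tr_{\C^2}L^\dagger L$ is a scalar, namely
\[
1+\frac{k}{2(k+1)}\bigl(|e_{k+1}(u)|^2-1\bigr)
=\exp\bigl(2\kappa\eta_k(\mu)+O(\kappa^2)\bigr).
\]
Then $f(0)$ is the $(x-a)$-th power of this scalar.

For the time dependence we use Sutherland's identity \cite{Su}, which here
reads $[P_{j,j+1},L_{j+1}L_j]=(L_{j+1}-L_j)/(w+k)$. The sum over $j$
telescopes, and by (L2) the factor $L$ at the left end acts as the identity.
Thus, up to $e^{-cN}$,
\[
[H',\sM_x]\Phi_{I,s}
=\Bigl(\frac{L_x-1}{w+k}+[P_{x,x+1},L_x]\Bigr)\sM_{x-1}\Phi_{I,s}.
\]
Insert this in
$f'=2\Re\langle\sM_x\Phi_{I,s},\,i[H',\sM_x]\Phi_{I,s}\rangle$, and use (L3)
to trace out the sites $x$ and $x+1$. The commutator with $P_{x,x+1}$
disappears under the trace over $x+1$. The other term is a scalar by Schur's
lemma. We obtain $f'=\gamma f+O(e^{-cN})$ with
\begin{align*}
\gamma&=2\Re\frac{i\,\tau(L^\dagger(L-1))}{w+k}
=-2|e_{k+1}(u)|^2\Im\eta_k(u)\\
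&=-2\kappa\eta_k'(\mu)+O(\kappa^2).
\end{align*}
Hence $f(s)\le Ce^{2\kappa\bar Q_k}$, where
$\bar Q_k=(x-a)\eta_k(\mu)-s\eta_k'(\mu)$.

By (\ref{eq:TU}) and Lemma \ref{lem:unload}, $\E|T_k(u)|^2\le4f(s)$. By
(\ref{eq:Qbound}), $|T_k(u)|^2=\exp(2\kappa Q_k(\mu)+O(1))$. Using both
signs of $\kappa$ we get $\E\exp(4|Q_k(\mu)-\bar Q_k|/\sqrt N)\le C$, and
the Schwarz inequality gives (\ref{eq:conc}).

Next, $|D(\lambda)|^2=\exp(2Y(\mu)\Im\lambda+O(1))$. So (\ref{eq:conc}) and
the second formula in (\ref{eq:TU}) give
\[
\|G_x(\lambda)\Phi_{I,s}\|_2\le
C\exp\bigl(-(x\phi_n(\mu)-\bar Y)\Im\lambda\bigr).
\]
The operator $X$ commutes with $G_x$. We pass from $G_x$ to $G_{x'}$ by Lemma
\ref{lem:strip} for $x'\le4N$, and beyond that by Lemma \ref{lem:unload} and
$|e_n(\lambda)|\ge1$. Summation over $x'$ proves (\ref{eq:decay}).
\end{proof}

For vectors indexed by a set of modes of one cell, we write
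$X_y\approx X'_y$ if
\[
\sum_y\|X_y-X'_y\|_2^2\le R^CN^{1/8}.
\]

\begin{lemma}\label{lem:fourier}
Let $F$ be a Hilbert space valued function, analytic on the half disc
$|\lambda-\mu|\le N^{-1/2}$, $\Im\lambda\ge0$. Suppose that
$\|F\|\le N^Ce^{-q\Im\lambda}$ there, and that $\|F\|\le R^C\sqrt N$ on the
diameter. Then $F[y]\approx0$ on any progression of step $2\pi/h$ contained
in $y\le q-\Delta/2$. The same holds with $\Lambda$ replaced by
$(\mu-h,\mu]$.
\end{lemma}

\begin{proof}
We may take $q=0$. Let $|\Re\lambda-\mu|\le h$ and
$\kappa=\Im\lambda\le\frac12N^{-1/2}$. The harmonic measure of the arc, seen
from $\lambda$, is at most $C\kappa\sqrt N$. As $\log\|F\|$ is subharmonic,
\[
\|F(\lambda)\|\le R^C\sqrt N\exp(C\kappa\sqrt N\log N).
\]
Deform $\Lambda$ into the other three sides of the rectangle of height
$\frac12N^{-1/2}$. There $|e^{-iy\lambda}|=e^{-\kappa|y|}$, and
$|y|\ge\frac12N^{7/8}$. Hence $\|F[y]\|\le R^C\sqrt{N/h}/|y|$. The sum of the
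squares is at most $R^CN/\Delta$.
\end{proof}

\begin{proposition}\label{pr:loc}
Fix a good cell and an interval $I=(-N,b]$ with $b\le2N$. Put
$\tilde y=y+|I|\eta(\mu)$. For $-N\le x\le b$ we have
\begin{align}
D(\mu)^{1/2}\scc_y\Phi_{I_0}&\approx Z[y]\Phi_{I_0}
&&\text{for all }y,\label{eq:l1}\\
D(\mu)Z^\vee[\tilde y]\Phi_I&\approx Z[y]\Phi_I
&&\text{for all }y,\label{eq:l2}\\
Z^{>x}[y]\Phi_I&\approx0
&&\text{for }y\le y_x-\Delta,\label{eq:l3}\\
Z^{\vee,\le x}[\tilde y]\Phi_I&\approx0
&&\text{for }y\ge y_x+\Delta.\label{eq:l4}
\end{align}
If $b\ge N$, then also
\begin{align}
Z[y]W\Phi_I&\approx WZ[y]\Phi_I
&&\text{for }y\le y_*-\Delta,\label{eq:l5}\\
Z^\vee[\tilde y]W\Phi_I&\approx WZ^\vee[\tilde y]\Phi_I
&&\text{for }y\ge y_*+\Delta.\label{eq:l6}
\end{align}
\end{proposition}

\begin{proof}
The two sides of (\ref{eq:l2}) are Fourier coefficients of functions which
differ by the factor $\exp i\int_\mu^\lambda(Y-|I|\eta(\mu))$. Here $Y$ is
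evaluated after the removal of one $n$-string, which changes it by $O(n)$.
By (\ref{eq:Qbound}) and (\ref{eq:conc}), the phase is
$O(N^{-1/4}\log^2N)$ outside an event of probability $N^{-10}$. There are at
most $4N$ strings, and by Lemma \ref{lem:density} their mean number in the
cell is at most $R^CN^{1/4}$. So Parseval's formula gives (\ref{eq:l2}). The
same argument with half the phase gives (\ref{eq:l1}).

Relation (\ref{eq:l3}) follows from Lemmas \ref{lem:density},
\ref{lem:conc} and \ref{lem:fourier} with $s=0$.

For (\ref{eq:l5}) let $O$ be supported in $(-r,r]$ and put
\[
F(\lambda)=e^{-it\phi_n(\lambda)}[Z(\lambda),O]\,\Phi_{I,t}
=e^{-it\phi_n(\lambda)}[Z^{>-r}(\lambda),O]\,\Phi_{I,t}.
\]
By (\ref{eq:decay}), $F$ satisfies the first hypothesis of Lemma
\ref{lem:fourier} with $q=y_*+O(r)$. Theorem \ref{th:BT} gives
$e^{-itH}Z(\lambda)e^{itH}=e^{-it\phi_n(\lambda)}Z(\lambda)$. Also
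$\int\|Z(\lambda)\psi\|^2d\lambda\le M\|\psi\|^2$ for states with at most $M$
magnons. So by (L1) and (L2), the functions $e^{itH}F(\lambda)$ and
$[Z(\lambda),W]\Phi_I$ differ by $e^{-cN}$ in $L^2(d\lambda)$. Both are
analytic and bounded by $N^C$ within distance $1/N$ of the diameter. They
therefore differ by $e^{-cN}$ at each point of it. Since $W$ commutes with
$\Phi_I$, Lemma \ref{lem:density} now gives the second hypothesis, and
(\ref{eq:l5}) follows.

Finally we reflect the chain. This preserves $H'$ and replaces $I$, $x$,
$\mu$ by $(-b,N]$, $-x$, $-\mu$. The functions $\phi_n$ and $\eta$ are even.
Thus the exponent $x\phi_n-\bar Y$ in (\ref{eq:decay}) is replaced by
\[
-\bigl(x\phi_n+(b-x)\eta+s\eta'\bigr)(\mu)
=-\bigl(x\phi_n(\mu)-\bar Y+|I|\eta(\mu)\bigr).
\]
By (\ref{eq:refl}) frequencies change sign, so (\ref{eq:l3}) and
(\ref{eq:l5}) become (\ref{eq:l4}) and (\ref{eq:l6}).
\end{proof}

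For the two families of a good cell, let $m^\pm=|\cY^\pm|$ and let
$\nu^\pm=\sum_{y\in\cY^\pm}\|\scc_y\Phi_{I_0}\|_2^2$ be the mean number of
strings in them. Then
\begin{equation}\label{eq:count}
\begin{aligned}
m^++m^-&=(d+1)|I_0|\rho_n(\mu)h+O(N^{1/8}),\\
\nu^++\nu^-&=|I_0|\rho_n(\mu)h+O(R^CN^{1/8}).
\end{aligned}
\end{equation}
The first line follows from (\ref{eq:ratio}). For the second, Lemma
\ref{lem:density} gives the mean number of strings in the whole cell. On
$\cH_{I_0}$ we have $Z=Z^{>-N}$ and $Z^\vee=Z^{\vee,\le x_0}$. So by
(\ref{eq:l1})--(\ref{eq:l4}), the modes with $y\le y_{-N}-\Delta$ or
$y\ge y_{x_0}+\Delta$ contribute $O(R^CN^{1/8})$. There are $O(N^{1/8})$
other modes outside the families, and each holds at most one string.

\begin{proof}[Proof of (\ref{eq:B})]
The mean number of magnons is $|I_0|/2$. By (\ref{eq:rho}),
\[
\sum_{n\le R}n\int_{-R}^R\rho_n=\frac12-O(1/R).
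\]
With (\ref{eq:count}), the mean number of strings in the remaining modes is
therefore at most
\[
\nu_0=CN/R+R^CN^{7/8}.
\]

We also need a crude bound on the tails. Only $n\le2N$ occurs. Since
$\|K-1\|\le Cn/|\lambda|$, the carrier leaves $I_0$ nonempty with amplitude
at most $CnN/|\lambda|$. The bound on $\|v\|$ and Lemma \ref{lem:unload} then
give, for all $n$ and real $\lambda$,
\[
\|\scc_n(\lambda)\Phi_{I_0}\|_2\le\frac{N^C}{1+|\lambda|},\qquad
\|\partial_\lambda\scc_n(\lambda)\Phi_{I_0}\|_2\le(N+|\lambda|)^C .
\]
The second bound uses (\ref{eq:Qbound}) and Cauchy's estimate for $Z_n$ on a
disc of radius $(N+|\lambda|)^{-4}$.

To the mode $g$ with $\mu=jh$ and $y=2\pi l/h$ assign the size
$|g|=N+|j|+|l|$, and let $\pi_g$ be its mean occupation. By the first bound,
the modes with $|j|>J$ have total occupation at most $N^C/J$. By the second
and integration by parts, $\pi_g\le(N+|j|)^C/l^2$. Hence
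$\sum_{|g|>J}\pi_g\le N^CJ^{-c}$ for all $J$. Gibbs' inequality with the
energies $5\log|g|$ bounds the entropy of one copy of the remaining modes by
\[
5\sum_g\pi_g\log|g|+\sum_g\log(1+|g|^{-5})\le C\nu_0\log N .
\]
The entropy of both copies is at most twice as large.
\end{proof}

For (\ref{eq:A}) we need a lower bound on the pairing.

\begin{proposition}\label{pr:pair}
For either family of a good cell,
\[
\Bigl\|\sum_{y\in\cY^\pm}\scc_y\Psi\scc_y^\dagger\Bigr\|_2
\ge\sqrt d\,\nu^\pm-R^CN^{3/16}.
\]
\end{proposition}

\begin{proof}
The left side does not depend on the right end $b$ of $I$. Consider the
contraction $\sD=\Pi_ID(\mu)\Pi_I$ on $\cH_I$. By (\ref{eq:TU}),
$\tau(\sD^\dagger\sD)$ is the probability that the carrier is empty in the
state $\mathcal E^{|I|}(\ket{00}\bra{00})$. By Lemma \ref{lem:mix} we can
choose $b\in[N,2N]$ with
\begin{equation}\label{eq:small}
\tau(\sD^\dagger\sD)\le d^{-1}+R^C/N .
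\end{equation}

Let $y$ range over the family. The operator $B_y=(Z-Z^{>x_0})[y]$ acts only
on the sites $\le x_0$, and it preserves $\cH_{I_0}$ and $\cH_I$. By
(\ref{eq:l3}) and (\ref{eq:l1}),
\begin{equation}\label{eq:By}
Z[y]\Phi_I\approx B_y\Phi_I,\qquad
D(\mu)^{1/2}\scc_y\Phi_{I_0}\approx B_y\Phi_{I_0}.
\end{equation}
Let $A_y=\Pi_{I_0}D(\mu)^{1/2}\scc_y\Pi_{I_0}\ot1$, which is a contraction on
$\cH_I$. For operators on $\cH_I$ we omit the factor $\Phi_I$ in the relation
$\approx$. Then (\ref{eq:By}) gives
\[
A_y\approx B_y,\qquad\sum_y\tau(A_yA_y^\dagger)=\nu^\pm+O(R^CN^{1/8}).
\]

The operator $Z^\vee-Z^{\vee,\le-N}$ preserves $\cH_I$. So (\ref{eq:l2}) and
(\ref{eq:l4}) give $(1-\Pi_I)D(\mu)^\dagger B_y\Phi_I\approx0$, and hence
\[
\sD\sD^\dagger B_y\approx B_y .
\]
As $W$ commutes with $\Pi_I$, the relations (\ref{eq:l5}), (\ref{eq:l6}) and
(\ref{eq:l2}) give
\[
B_yW\approx WB_y\ \text{ on }\cY^-,\qquad
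\sD^\dagger B_yW\approx W\sD^\dagger B_y\ \text{ on }\cY^+ .
\]
Put $\Theta=\sD\sD^\dagger W^\dagger$ for $\cY^-$ and
$\Theta=\sD W^\dagger\sD^\dagger$ for $\cY^+$. In both cases $\Theta$ is a
contraction and $\Theta B_yW\approx B_y$. Hence $\Theta A_yW\approx A_y$. The
family has at most $CN^{1/4}$ modes, so by the Schwarz inequality
\[
\tau\Bigl(\Theta\sum_yA_yWA_y^\dagger\Bigr)=\nu^\pm+O(R^CN^{3/16}).
\]
Since $\tau(\Theta^\dagger\Theta)\le\tau(\sD^\dagger\sD)$, the bound
(\ref{eq:small}) yields
\[
\Bigl\|\sum_yA_yWA_y^\dagger\Phi_I\Bigr\|_2\ge\sqrt d\,\nu^\pm-R^CN^{3/16}.
\]
The operator on the left is a compression of a unitary conjugate of
$\sum_y\scc_y\Psi\scc_y^\dagger$, which proves the claim.
\end{proof}

\begin{proof}[Proof of (\ref{eq:A})]
Take a nonempty family, with $m$ modes and mean number of strings $\nu$. Its
two copies form the space of operators on the exterior algebra
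$\bigwedge\C^m$. On this space define
\[
\cJ^-X=\sum_y\scc_yX\scc_y^\dagger,\qquad\cJ^+=(\cJ^-)^\dagger,\qquad
\cJ^3=\tfrac12(\mathcal N-m),
\]
where $\mathcal N$ counts the particles in both copies. Terms belonging to
different modes commute, and these operators represent $\mathfrak{su}(2)$.
Let $j$ be the spin and $r=m-2j$. The multiplicity of the spin $j$ is at
most the dimension $\binom{2m}{r}$ of the weight space $\cJ^3=-j$. So its
isotypic component has dimension at most $(m+1)(2m)^r$. Measuring $j$ does
not decrease the entropy, and hence
\begin{equation}\label{eq:Sr}
\cS(\cY^\pm)\le2\log(m+1)+\langle r\rangle\log(2m).
\end{equation}

Here $\langle\cdot\rangle$ is the expectation in $\Psi$. We have
$\langle\cJ^3\rangle=\nu-m/2$. The Jordan--Wigner sign is the same for all
modes of the family, so $\langle\cJ^+\cJ^-\rangle$ is the square of the norm
in Proposition \ref{pr:pair}. From
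\[
\tfrac m2(j+1)\ge j(j+1)=\cJ^+\cJ^-+(\cJ^3)^2-\cJ^3
\]
and $\nu\le m$ we obtain
\begin{equation}\label{eq:r}
\begin{aligned}
0\le\langle r\rangle
&\le4+\frac4m\bigl(m\nu-\nu^2-\langle\cJ^+\cJ^-\rangle\bigr)\\
&\le\frac{4\nu}m\bigl(m-(d+1)\nu\bigr)+R^CN^{3/16}.
\end{aligned}
\end{equation}
Put $\epsilon^\pm=m^\pm-(d+1)\nu^\pm$. If $\epsilon^\pm<0$, then
$\nu^\pm/m^\pm>1/(d+1)$, and (\ref{eq:r}) shows that
$\epsilon^\pm\ge-R^CN^{3/16}$. On the other hand
$\epsilon^++\epsilon^-=O(R^CN^{1/8})$ by (\ref{eq:count}). So both
$\epsilon^\pm$ are at most $R^CN^{3/16}$. Now (\ref{eq:r}) gives
$\langle r\rangle\le R^CN^{3/16}$, and (\ref{eq:Sr}) gives (\ref{eq:A}).
\end{proof}

This establishes (\ref{eq:goal}), and with it Theorem \ref{th:main}.

\begin{example}
Take $n=1$. The carrier is a single spin $1$, so $d=3$. By (\ref{eq:rho}) the
$1$-strings have density $1/6$ and contain a third of all magnons. To leading
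order a family of $m$ modes holds $m/4$ strings. Its pseudospin has
longitudinal part $-m/4$ and transverse part of length $\sqrt3\,m/4$, so its
length is the maximal value $m/2$. Each copy of the family alone is far from
pure, but the two copies together have entropy $o(m)$.
\end{example}

\section{Matrix Product Operators}\label{sec:mpo}

The question of Prosen and \v Znidari\v c \cite{PZ} concerned the cost of
representing $O(t)$ as a matrix product operator. The bond dimension of such
a representation is the largest Schmidt rank across a bond. The light cone
alone gives an approximation of bond dimension $e^{O(t)}$. See \cite{Do} for
the general relation between this cost and operator entropies. Theorem
\ref{th:main} lowers the exponent.

\begin{corollary}\label{cor:mpo}
Fix a local operator $O$ and $0<\varepsilon<1$. For all large $t$ there is a
matrix product operator $X$ on $O(t)$ sites, of bond dimension at most
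\[
\exp\bigl(C_O\,t^{1-\delta/2}/\varepsilon\bigr),
\]
such that $\tau(|O(t)-X|^2)\le\varepsilon^2$.
\end{corollary}

\begin{proof}
Replace $O(t)$ by $W$, and group its support into blocks of
$\ell=\lceil t^{1-\delta/2}/\varepsilon\rceil$ sites. There are at most
$Ct/\ell$ bonds between blocks. By \cite[Lemma 1]{VC}, the Schmidt ranks at
all these bonds can be reduced to $D$, with a squared error at most twice the
sum of the tails $\sum_{j>D}p_j$. By (\ref{eq:markov}) and Theorem
\ref{th:main}, it suffices to take
$\log D=C_O\,t^{2-\delta}/(\ell\varepsilon^2)$. Across a bond inside a block
the rank is then at most $4^\ell D$.
\end{proof}

The corollary bounds the size of the representation. It does not provide an
algorithm to find it.

The power of $t$ in our estimates has two sources. We replaced the phase
shifts by their means, although they fluctuate on the scale $\sqrt t$. We also
discarded the strings of large length or rapidity. A proof of the logarithmic
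law along these lines would have to retain both. The isotropy entered through
Theorem \ref{th:BT} and the $SU(2)$ invariance of the carriers, and we make no
claim about the anisotropic chain.

\appendix

\section{Normalization of the Strings}\label{app:norm}

The Plancherel measure of \cite{BT} gives unit weight to the eigenfunctions
which, for widely separated clusters, reduce to a product of normalized bound
state waves with a coefficient of modulus one. We check that (\ref{eq:BT}) has
this normalization.

For a single string $z_j=\lambda+i(2j-n-1)/2$, only the identity permutation
contributes to $\hat\psi$, and $\prod_{j<l}\zeta(z_j,z_l)=n!$. The modulus of
the wave function decays in the gap $x_{j+1}-x_j$ with the ratio
\[
\theta_j=\prod_{l>j}|\xi(z_l)|=\frac{|z_j+i/2|}{|\lambda+in/2|},\qquad
\frac{\theta_j^2}{1-\theta_j^2}=\frac{|z_j+i/2|^2}{j(n-j)} .
\]
The squared norm for fixed $x_1$ is therefore
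\[
\frac{n!^2}{\prod_{j=1}^n|z_j-i/2|^2}\prod_{j=1}^{n-1}\frac{|z_j+i/2|^2}{j(n-j)}
=\frac{n^2}{\lambda^2+n^2/4}=n\phi_n(\lambda).
\]
The momentum $p$ of the cluster satisfies $|dp/d\lambda|=\phi_n$. Dividing the
measure $dp/2\pi$ by the squared norm gives $d\lambda/(2\pi n)$. When the
cluster $\fs$ lies far to the left of $\fs'$, the product of their wave
functions occurs with the coefficient $\zeta(\fs,\fs')$. This accounts for the
factors $\omega$. Their signs are a convention.

\section{Mixing of the Carrier}\label{app:mix}

We prove Lemma \ref{lem:mix}. Let $X$ be a traceless operator on $\cV_n$, and
put
\[
\epsilon^2=\|[K,X\ot1]\|_2^2=4\Re\langle X,(1-\mathcal E)X\rangle .
\]
It suffices to show that $\|X\|_2\le R^C\epsilon$. For then $1-\mathcal E$ has
an inverse of norm at most $R^C$ on traceless operators, and the sum in the
lemma telescopes.

Let $\bS_1,\bS_2$ now be the spins of $V_{n-1},V_{n+1}$, and let
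$\mathbf J=\bS_1+\bS_2$. The space $\cV_n$ contains each spin $j=1,\dots,n$
once. With $\alpha=i\lambda+\frac12$, the numerator of $K$ is
\[
\alpha^2+\bS_1\cdot\bS_2+(\alpha\mathbf J+i\bS_1\times\bS_2)\cdot\bsig .
\]
So $X$ commutes, up to $R^C\epsilon$, with $\bS_1\cdot\bS_2$ and with the
components of $\alpha\mathbf J+i\bS_1\times\bS_2$. All equalities in the next
paragraph hold up to such an error.

The eigenvalues of $\bS_1\cdot\bS_2$ differ by at least $1$, so $X$ is block
diagonal in $j$. The operator
$i\bS_1\times\bS_2=\pm[\bS_1\cdot\bS_2,\bS_1]$ has no diagonal blocks, and
$|\alpha|\ge\frac12$. Hence $X$ commutes with $\mathbf J$. The nonzero
eigenvalues of the Casimir operator in the adjoint action are at least $2$, so
$X$ is a scalar $X_j$ on each block. Between the blocks $j-1$ and $j$, the
operator $i\bS_1\times\bS_2$ equals $\pm j\bS_1$. The Clebsch--Gordan
coefficients give
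\[
|\bra{j,0}S_1^3\ket{j-1,0}|^2=\frac{(j^2-1)((n+1)^2-j^2)}{4(4j^2-1)}\ge c
\qquad(2\le j\le n).
\]
It follows that $X_j=X_{j-1}$.

Thus $X$ is within $R^C\epsilon$ of a scalar. Since it is traceless,
$\|X\|_2\le R^C\epsilon$. \qed

\end{document}
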